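\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\X}{{\mathcal X}}

\begin{document}

\title[Hasse invariants at rational points]{Hasse invariants at rational points: a polylogarithmic covering theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any smooth projective family over $\Q$, we cover the rational points of height at most $H$ on the base by $(\log H)^{O(1)}$ subvarieties. Each point has the same Hasse--Witt type as the generic point of its subvariety, at a set of primes of upper density close to $1$. For example, outside a fixed proper closed subset of the moduli space, at most $(\log H)^{O(1)}$ geometric isomorphism classes of smooth quintic threefolds over $\Q$ of height at most $H$ have only finitely many ordinary primes. The theorem also bounds the set of rational points at which the $A$-hypergeometric ratio $\Phi(\lambda)/\Phi(\lambda^p)$ can be evaluated on its Hasse domain for only finitely many $p$.
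\end{abstract}
\maketitle

\section{Introduction}

Let $n\geq 2$ and let ${\bf a}_0,\dots,{\bf a}_N\in\Z^n$ be distinct, with ${\bf a}_0$ the only lattice point interior to the convex hull $\Delta$ of the others. Put $f_\lambda=\sum_{j=0}^N\lambda_jx^{{\bf a}_j}$, and write $c_k(\lambda)$ for the coefficient of $x^{k{\bf a}_0}$ in $(\sum_{j=1}^N\lambda_jx^{{\bf a}_j})^k$. The associated $A$-hypergeometric series and its truncation at a prime $p$ are
\[ \Phi(\lambda)=\sum_{k=0}^\infty c_k(\lambda)(-\lambda_0)^{-k},\qquad \Phi_1(\lambda)=\sum_{k=0}^{p-1}c_k(\lambda)(-\lambda_0)^{-k}. \]
Adolphson and Sperber \cite{AS} proved that, for odd $p$, the ratio $\Phi(\lambda)/\Phi(\lambda^p)$ continues analytically to the Hasse domain
\[ {\mathcal D}_+(p)=\{\lambda\mid |\lambda_j/\lambda_0|_p\leq 1\text{ for all $j$, and }|\Phi_1(\lambda)|_p=1\}. \]
The last condition says that the Hasse invariant of the hypersurface $f_\lambda=0$ is nonzero modulo $p$.

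Here we fix a rational $\lambda$ and let $p$ vary. Does $\lambda$ belong to ${\mathcal D}_+(p)$ for infinitely many~$p$? For nondegenerate $f_\lambda$ with $\lambda_0\neq0$, this is a case of the conjecture that every smooth projective variety over a number field has infinitely many primes of ordinary reduction. The conjecture is attributed to Serre for abelian varieties; see \cite{JR,MS} for the general case and for its weak form.

We treat arbitrary families. Let $X$ be a smooth projective variety over a perfect field of characteristic $p$ whose Hodge spectral sequence degenerates. Each $H^w_{\rm dR}(X)$ carries the decreasing Hodge filtration $F^i$ and the increasing conjugate filtration $C_j$, where $C_j/C_{j-1}$ is the Frobenius twist of $F^j/F^{j+1}$. We call the array
\[ \big(\dim (F^i\cap C_j)\big)_{w,i,j} \]
the {\it Hasse--Witt type}\/ of $X$. The entry $\dim(F^1\cap C_0)$ is the corank of the Hasse--Witt matrix of $H^w(X,{\mathcal O}_X)$, and $X$ is ordinary exactly when $F^i\cap C_{i-1}=0$ for all $w$ and $i$ (see \cite[Section~2.3]{K2} and \cite[Section~1]{I}).

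Let $S\subseteq\PP^s$ be a quasi-projective variety over $\Q$ and let $\X\to S$ be smooth and projective. A subvariety of $S$ will be locally closed and defined over $\Q$, and its degree is that of its closure. If $V\subseteq S$ is geometrically irreducible, then so is its reduction $V_p$ for all large $p$. We let $\tau_p(V)$ be the Hasse--Witt type of the geometric generic fiber over $V_p$. In particular, this defines $\tau_p(t)$ for $t\in S(\Q)$. The height of $t$ is the largest absolute value of its coprime integer coordinates. Throughout, $H\geq 3$ and $0<\theta\leq 1/2$, densities are natural densities in the set of primes, and $C$ denotes a constant that depends only on the family.

\begin{theorem}\label{main}
There is a set ${\mathcal V}$ of geometrically irreducible subvarieties of $S$, with
\[ \sum_{V\in{\mathcal V}}\deg V\leq(\theta^{-1}\log H)^C, \]
such that every $t\in S(\Q)$ of height at most $H$ lies on some $V\in{\mathcal V}$ for which the set $\{p\mid\tau_p(t)=\tau_p(V)\}$ has upper density greater than $1-\theta$.
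\end{theorem}

There is no hypothesis on the monodromy, the Hodge numbers, or the reductions of the generic fiber. Members of ${\mathcal V}$ may be points, and about such points the theorem says nothing except that there are few of them. It is simplest for pencils, where the bound should be compared with the roughly $H^2$ points of height at most $H$ in $\PP^1(\Q)$.

\begin{corollary}\label{curve}
Let $S$ be a geometrically irreducible curve. For all but $(\theta^{-1}\log H)^C$ of the points $t\in S(\Q)$ of height at most $H$, one has $\tau_p(t)=\tau_p(S)$ for a set of primes of upper density greater than $1-\theta$. If $\X$ is a family of curves of genus $g$, or of abelian varieties of dimension $g$, with monodromy Zariski dense in ${\rm Sp}_{2g}$, then each of these fibers is ordinary at such a set of primes.
\end{corollary}

For the universal family of hypersurfaces the bound remains polylogarithmic, however large the moduli space.

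\begin{corollary}\label{hyp}
Suppose $w\geq3$ and $d\geq 6$, or $(w,d)=(3,5)$. There is a proper closed subset $Z$ of the space of smooth hypersurfaces of degree $d$ in $\PP^{w+1}$, independent of $H$ and $\theta$, with the following property. The hypersurfaces over $\Q$ of height at most $H$ that lie outside $Z$, and whose ordinary primes have upper density at most $1-\theta$, fall into at most $(\theta^{-1}\log H)^C$ isomorphism classes over $\overline{\Q}$.
\end{corollary}

For the series $\Phi$ we obtain the following statement.

\begin{corollary}\label{toric}
Call $\lambda\in\PP^N(\Q)$ exceptional if $\{p\mid\lambda\in{\mathcal D}_+(p)\}$ has upper density at most $1-\theta$. The exceptional points of height at most $H$ lie on a hypersurface of degree at most $(\theta^{-1}\log H)^C$. If $\lambda_1,\dots,\lambda_N\in\Q$ are fixed and $f_\lambda$ is nondegenerate with respect to $\Delta$ for some $\lambda_0$, then at most $(\theta^{-1}\log H)^C$ values $\lambda_0\in\Q$ of height at most $H$ give an exceptional point, where $C$ now depends on the pencil.
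\end{corollary}

{\bf Example:} The Hasse invariant of the Dwork hypersurface $x_1^n+\dots+x_n^n+\lambda_0x_1\cdots x_n=0$, $n\geq3$, is $\lambda_0^{p-1}$ times
\[ \sum_{0\leq l\leq (p-1)/n}\frac{(nl)!}{(l!)^n}(-\lambda_0)^{-nl}. \]
By Corollary~\ref{curve}, with at most $(\log H)^{O(1)}$ exceptions, every rational $\lambda_0$ of height at most $H$ makes this sum a $p$-adic unit for infinitely many $p$.

{\bf Remark:} The conjecture for an individual variety remains open. Our proof does not identify the exceptional fibers, and it gives upper density rather than density. At primes where $V_p$ is not generically ordinary, it controls the Hasse--Witt type but not the Newton polygon.

Infinitely many ordinary primes are known to exist for elliptic curves and abelian surfaces \cite{O,Saw}, for K3 surfaces \cite{JR,BZ}, and for various abelian varieties with small Mumford--Tate group or extra endomorphisms \cite{P,F,CLMPT}. A recent account is in \cite{CL}. Those proofs combine the Weil bounds with the Chebotarev theorem. They do not apply to a general abelian threefold or quintic threefold, for which a Frobenius trace divisible by $p$ can take too many values. Ordinarity of the generic fiber modulo $p$ is a different question, treated for instance by Illusie \cite{I} and Zhu \cite{Z}. Theorem~\ref{main} transfers such information to rational fibers. Its form is modeled on the counting theorems of Pila--Wilkie \cite{PW}, Binyamini--Novikov--Zak \cite{BNZ}, and Ellenberg--Lawrence--Venkatesh \cite{ELV}.

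To prove it, we transport the Hodge filtration at each exceptional point $t$ along the Gauss--Manin connection. This gives a formal leaf over $\Q$. Modulo $p$ and to order $p$, the leaf satisfies two kinds of equations of degree $O(p)$. One equation comes from the conjugate filtration, which is horizontal by a theorem of Katz \cite{K1,K2}. The others are $x^p=t$, which hold because $t$ is rational. If the coordinates of $t$ are treated as extra variables, the number of independent equations exceeds the dimension of the base. This makes an interpolation determinant divisible by too many primes.

The tools have well-known sources. The substitution of $x^p$ for $t$ is Stepanov's \cite{Ste}; Heath-Brown \cite{HB} applied that method to a truncated solution of a differential equation. The determinant method is due to Bombieri and Pila \cite{BP}, and its use with many primes at once to Salberger \cite{Sal}. Reductions of formal leaves modulo almost all primes were exploited by the Chudnovskys, Andr\'e, and Bost (see \cite{Bo}). Our zero estimate is a Wronskian argument in the manner of Shidlovskii and of Bertrand--Beukers \cite{BB}, followed by an inequality of Waldschmidt and Skoda.

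Below, ``large $p$'' allows finitely many exceptions, which may depend on the subvarieties and points under discussion.

\section{Conjugate filtration}

In this section we express a change of Hasse--Witt type by an equation of degree $O(p)$, and we bound the denominators of horizontal sections.

It suffices to prove Theorem~\ref{main} for each member of a finite stratification of $S$. We take the strata smooth and irreducible, each being the locus where one polynomial is nonzero on a closed subvariety of an affine chart. Adjoin the inverse of that polynomial as a coordinate. This replaces $H$ by a fixed power of $H$, and forgetting the new coordinate does not raise degrees.

We may therefore assume that $S$ is closed in $\A^s$, and that $S$ and $\X\to S$ are defined and smooth over a ring $\Z[1/M_0]$. We may also assume that the relative Hodge and de Rham cohomology modules are free and commute with base change, and that the Hodge spectral sequence degenerates. Let $\HH^w$ be the $w$-th de Rham module, with its Gauss--Manin connection $\nabla$, and fix a basis adapted to the Hodge filtration.

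Over $S_p=S\otimes\F_p$ the $C_j$ are $\nabla$-stable subbundles. The Cartier isomorphism identifies $C_j/C_{j-1}$ with the Frobenius pullback ${\rm Fr}^*(F^j/F^{j+1})$, and pullbacks of sections are horizontal (\cite[Section~7]{K1}, \cite[Section~2.3]{K2}).

\begin{lemma}\label{degree}
Let $h$ be the rank of $C_j\subseteq\HH^w$. For large $p$, the line bundle $\det C_j\subseteq\bigwedge^h\HH^w$ has a horizontal generator $\omega$ whose coordinates are polynomials of degree at most $Cp$.
\end{lemma}

\begin{proof}
Fix a generator $\omega_0$ of $\det(\HH^w/F^{j+1})$ over $\Z[1/M_0]$, and let $\omega$ be the image of ${\rm Fr}^*\omega_0$ under
\begin{equation}\label{cartier}
{\rm Fr}^*\det(\HH^w/F^{j+1})\cong\det C_j\hookrightarrow\textstyle\bigwedge^h\HH^w.
\end{equation}
This is a horizontal generator, and we must bound its poles.

Let $\bar S$ be the normalization of the closure of $S$ in $\PP^s$, and let $\Gamma$ be a component of $\bar S_\Q\setminus S_\Q$. Near the generic point of $\Gamma$, regard $\bar S_\Q$ as a curve over a finitely generated field and apply semistable reduction \cite{KKMS}. We obtain a smooth variety $S'$, dominant and generically finite over $\bar S_\Q$, a smooth divisor $\{\xi=0\}$ dominating $\Gamma$, and a projective semistable family over $S'$ that agrees with the pullback of $\X$ where $\xi\neq0$. Its logarithmic Hodge and de Rham sheaves are locally free and its Hodge spectral sequence degenerates (\cite{St}, \cite[Corollary~7.2]{IKN}). After shrinking $S'$, we may assume that these sheaves are free and spread everything out over a localization of $\Z$.

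For large $p$, the logarithmic Cartier isomorphism \cite[Theorem~4.12]{Ka} identifies the $E_2$ terms of the conjugate spectral sequence with the Frobenius pullbacks of the logarithmic Hodge sheaves. These are free, and the differentials vanish where $\xi\neq0$, so they vanish everywhere. Thus \eqref{cartier} extends to a regular map of the logarithmic bundles. Our fixed bases differ from logarithmic bases by matrices whose poles along $\xi=0$, and those of their inverses, are bounded independently of $p$. Hence the coordinates of $\omega$ have poles of order at most $Cp$ along $\xi=0$, and therefore along the reduction of $\Gamma$.

For large $p$ the scheme $\bar S_p$ is normal, so these coordinates are sections of ${\mathcal O}(m)$ on $\bar S_p$, with $m=\lceil Cp\rceil$. By Serre vanishing they lift to $\bar S$. The module $\bigoplus_{m\geq0} H^0(\bar S,{\mathcal O}(m))$ is finitely generated over the coordinate ring of $\PP^s$, and each generator restricts to a polynomial on $S$. So a section of ${\mathcal O}(m)$ restricts to a polynomial of degree at most $m+O(1)$.
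\end{proof}

For each pair $(w,i)$, let $g=g(w,i)$ be the rank of $F^i\subseteq\HH^w$, and let $v_{w,i}\in\bigwedge^g\HH^w$ be the wedge of the basis of $F^i$. Put
\[ E=\bigotimes_{w,i,j}{\textstyle\bigwedge^g}\HH^w,\qquad v=\bigotimes_{w,i,j}v_{w,i}, \]
where $0\leq i,j\leq w$ and $\HH^w\neq0$. Let $r$ be the rank of $E$, and let $y=(y_1,\dots,y_r)$ be the coordinates in the induced basis, ordered so that $v=(1,0,\dots,0)$. Over $\C$, the bundle $E$ underlies a polarizable variation of Hodge structure. The smallest nonzero step of its Hodge filtration is the line spanned by $v$.

Let $\xi=(\xi_1,\dots,\xi_b)$ be variables, and let $x(\xi)\in S(K[[\xi]])$ for a field $K$ of characteristic zero. We write $y(\xi)=\sum y_\alpha\xi^\alpha$ for the horizontal section of the pullback of $E$ with $y(0)=v$. If the pulled-back connection matrix has coefficients in ${\mathcal O}[[\xi]]$ for a subring ${\mathcal O}\subseteq K$, then repeated differentiation gives
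\begin{equation}\label{factorial}
\alpha!\,y_\alpha\in{\mathcal O}^r.
\end{equation}
In particular, for $x(\xi)\in S(\Z_p[[\xi]])$ the terms of $y(\xi)$ of degree less than $p$ can be reduced modulo $p$.

\begin{lemma}\label{zp}
There is an integer $\kappa\geq 1$, depending only on the family, with the following property. Let $V\subseteq S_\Q$ be closed and geometrically irreducible. For large $p$ there is a polynomial $z_p\in\F_p[x,y]$, of degree at most $\kappa p$ in $x$ and a linear form in $y$, such that:

{\rm (a)} $z_p(x,v)$ is not identically zero on $V_p$;

{\rm (b)} if $x(\xi)\in S(\Z_p[[\xi]])$ and $x(0)$ reduces to a point of $V_p$ whose Hasse--Witt type is not $\tau_p(V)$, then $z_p(x(\xi),y(\xi))$ vanishes modulo $p$ in all degrees less than $p$.
\end{lemma}

\begin{proof}
Fix $(w,i,j)$, let $\omega$ be as in Lemma~\ref{degree}, and let $\rho$ be the generic rank on $V_p$ of the map $F^i\to\HH^w/C_j$. Define
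\[ \Psi:{\textstyle\bigwedge^g}\HH^w\to{\textstyle\bigwedge^{h+\rho}}\HH^w\otimes{\textstyle\bigwedge^{g-\rho}}\HH^w,\qquad f_1\wedge\dots\wedge f_g\mapsto\sum_{|I|=\rho}\pm(\omega\wedge f_I)\otimes f_{I^c}. \]
This is comultiplication followed by multiplication by $\omega$. It is therefore horizontal, and its matrix has entries of degree at most $Cp$. The vector $\Psi(v_{w,i})$ vanishes exactly at the points where $F^i\to\HH^w/C_j$ has rank less than $\rho$.

Choose a coordinate of $\Psi$ whose value on $v_{w,i}$ is not identically zero on $V_p$, and let $z_p$ be the tensor product of these linear forms over all $(w,i,j)$. Since $V_p$ is irreducible, (a) holds.

In (b), the rank drops at $x(0)$ for some $(w,i,j)$. The section $y(\xi)$ is a tensor product of horizontal sections, one of which has initial value $v_{w,i}$. Modulo $p$, the image of that factor under $\Psi$ is a truncated horizontal section with constant term zero. The differential equation determines its terms of degree less than $p$ from the constant term, so they all vanish.
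\end{proof}

The next lemma is Dwork's standard use of the Frobenius structure. Put $d_\nu={\rm lcm}(1,\dots,\nu)$, and recall that $d_\nu\leq e^{2\nu}$.

\begin{lemma}\label{denom}
There is an integer $c\geq1$, depending only on the family, such that $d_\nu^c\,y_\alpha\in\Z_p^r$ whenever $x(\xi)\in S(\Z_p[[\xi]])$ and $|\alpha|\leq\nu$.
\end{lemma}

\begin{proof}
For $p>\nu$ this follows from \eqref{factorial}, so let $p\leq\nu$. Let $Y(\xi)$ be the fundamental matrix of the pullback of $\HH^w$ with $Y(0)=1$. Let $U(\xi)$ be the matrix of the crystalline Frobenius for the lifting $\xi_i\mapsto\xi_i^p$. Both $U(\xi)$ and $p^wU(0)^{-1}$ are integral \cite[Sections~7 and~8]{BO}, and horizontality gives
\[ Y(\xi)=U(\xi)Y(\xi^p)U(0)^{-1}. \]
Iterating $m$ times shows that $p^{wm}Y(\xi)$ is integral in degrees less than $p^m$. We may take $m=2\,{\rm ord}_p\,d_\nu$, so $d_\nu^{2w}Y(\xi)$ is integral in degrees at most $\nu$. The coordinates of $y(\xi)$ are fixed integer polynomials in the entries of these matrices.
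\end{proof}

\section{Zero estimate}

In this section and the next, $V\subseteq S_\Q$ is closed and irreducible over $\Q$, of dimension $b\geq1$ and degree $\delta$, and $B\subseteq V(\Q)$ is a set of points of height at most $H$. We call a quantity {\it moderate}\/ if it is at most $(\delta\theta^{-1}\log H)^C$. A polynomial over $\Q$ {\it separates}\/ $B$ if it has moderate degree and vanishes on $B$ but not on $V$. Our goal is to find one when the points of $B$ are exceptional. We first choose local coordinates.

There are linear forms $\ell_1,\dots,\ell_b$ with coefficients in $\{0,\dots,\delta\}$ that have no common zero on the part of $\bar V$ at infinity. Indeed, by B\'ezout's theorem each successive form has only to be nonzero at $\delta$ or fewer prescribed points. The map $\ell:V\to\A^b$ is then finite of degree $\delta$. For $j=1,\dots,s$, let $Q_j(\ell,x_j)$ be the primitive irreducible integer polynomial that vanishes on $V$. It has degree at most $\delta$.

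If a polynomial in $(\ell,x_j)$ of degree at most $\deg Q_j$ vanishes on $B$ and is not proportional to $Q_j$, then it separates $B$. If there is no such polynomial, then $Q_j$ is determined up to a scalar by its vanishing on $B$, and Cramer's rule bounds its coefficients. Next, the polynomial $J=\prod_j\partial Q_j/\partial x_j$ has moderate degree and is nonzero on $V$, so we may discard from $B$ the zeros of $J$. The empty set is separated by $1$. In seeking a separating polynomial we may thus assume:
\begin{equation}\label{reduction}
\begin{gathered}
\text{the $Q_j$ have moderate logarithmic height,}\\
\text{and $B$ is a nonempty subset of $V^\circ=V\cap\{J\neq0\}$.}
\end{gathered}
\end{equation}
The map $\ell$ is \'etale on $V^\circ$. Hence $V$ has a smooth rational point and is geometrically irreducible.

For $t\in B$, let $x_t(\xi)\in V(\Q[[\xi]])$ be defined by $x_t(0)=t$ and $\ell(x_t(\xi))=\ell(t)+\xi$. Let $y_t(\xi)$ be the corresponding horizontal section. We call $(x_t,y_t)$ the {\it leaf}\/ through $t$. Let $q_t\leq H$ be the common denominator of the coordinates of $t$.

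\begin{lemma}\label{local}
There is a moderate $L\geq 1$ such that for each $t\in B$:

{\rm (a)} $x_t$ and $y_t$ are holomorphic near the complex polydisk $|\xi_i|\leq e^{-L}$, and on it the coordinates of $x_t$ have absolute value at most $2H$;

{\rm (b)} there is a positive integer $M_t\leq e^L$ such that $q_tx_t(M_t\xi)$ has integer coefficients and, for all $\nu$, so does $d_\nu^c\,y_t(M_t\xi)$ in degrees at most $\nu$.
\end{lemma}

\begin{proof}
Write $q_t^\delta Q_j(\ell(t)+\xi,t_j+\eta)=a_j\eta+Q_j^*(\xi,\eta)$. Here $a_j$ is a nonzero integer and $Q_j^*$ lies in the ideal $(\xi_1,\dots,\xi_b,\eta^2)$ of $\Z[\xi,\eta]$. Let $K\geq1$ bound the sum of the absolute values of the coefficients. We can take $\log K$ moderate. For $|\eta|=(4K)^{-1}$ and $|\xi_i|\leq(4K)^{-2}$ we have $|Q_j^*|<|a_j\eta|$. By Rouch\'e's theorem there is exactly one root with $|\eta|<(4K)^{-1}$, and it is holomorphic in $\xi$. As $y_t$ solves an integrable linear system with holomorphic coefficients, (a) follows.

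Replace $(\xi,\eta)$ by $(a_j^2\xi,a_j\eta)$ and divide by $a_j^2$. The resulting equation can be solved recursively over $\Z$. So with $M=M_0q_t\prod_j|a_j|$, the series $x_t(M^2\xi)-t$ has integer coefficients and no constant term. The connection matrix of $E$ has the form $\sum_jG_j(x)\,dx_j$ with fixed polynomial matrices $G_j$ over $\Z[1/M_0]$. Hence its pullback along $x_t(M^m\xi)$ has integer coefficients for some $m\geq2$ depending only on the family.

Put $M_t=M^{m+1}$. At primes $p\mid M$, the assertion about $y_t$ follows from \eqref{factorial}, because $M^{|\alpha|}/\alpha!$ is $p$-integral. At the other primes it follows from Lemma~\ref{denom}.
\end{proof}

We next show that all the leaves satisfy the same equations homogeneous in $y$. Let $\M_k$ be the smallest $\nabla$-stable subbundle of $E^{\otimes k}$ over $V^\circ_\C$ that contains $v^{\otimes k}$, and let $m_k$ be its rank. A polynomial $F(x,y)$ that is homogeneous of degree $k$ in $y$ defines a linear form on symmetric tensors by $\langle F,y^{\otimes k}\rangle=F(x,y)$. It thus gives a section of $\M_k^\vee$.

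\begin{lemma}\label{irred}
Let $t\in B$. Then $F(x_t,y_t)=0$ if and only if $F$ is zero on $\M_k$.
\end{lemma}

\begin{proof}
By Deligne \cite[Proposition~1.13]{D}, a polarizable variation of Hodge structure on a smooth connected complex variety is a direct sum of complex subvariations with irreducible monodromy. The smallest nonzero step of the Hodge filtration of $E^{\otimes k}$ is the line spanned by $v^{\otimes k}$, so this line lies in one summand. That summand contains $\M_k$ and hence equals it. Thus $\M_k$ has irreducible monodromy.

The germ $y_t^{\otimes k}$ is a nonzero horizontal section of $\M_k$, which proves one implication. Conversely, the horizontal germs of $\M_k$ at $t$ that pair to zero with $F$ form a subspace. It is stable under monodromy because $F$ is single valued. If it contains $y_t^{\otimes k}$, it is everything.
\end{proof}

Let $A$ be the image of the map $\Q[x,y]\to\Q[[\xi]][T]$ given by $x\mapsto x_t$ and $y\mapsto Ty_t$. By Lemma~\ref{irred}, the kernel is independent of $t$, and its elements vanish on $V$ when $y=v$. The ring $A\otimes\C$ embeds in $\C[[\xi]][T]$, so it is a domain.

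Let $A(D,k)\subseteq A$ be the image of the polynomials of degree at most $D$ in $x$ that are homogeneous of degree $k$ in $y$. Put $\chi(D,k)=\dim A(D,k)$. For fixed $k$, the sum $\bigoplus_DA(D,k)$ is a finitely generated graded module of rank $m_k$ over the homogeneous coordinate ring of $\bar V$. Therefore
\begin{equation}\label{hilbert}
\chi(D,k)\sim\delta m_kD^b/b!\qquad(D\to\infty).
\end{equation}
We shall also need two bounds that do not depend on $V$:
\begin{equation}\label{macaulay}
m_k\leq(k+1)^r,\qquad km_k\leq(k+r-1)m_{k-1}.
\end{equation}
To prove them, note that $m_k$ is the Hilbert function of a graded quotient of $\Q(V)[y]$. It therefore counts the monomials of degree $k$ outside an initial ideal, which gives the first bound. The sum of the exponents of all these monomials is $km_k$. Each one that involves $y_i$ has the form $y_iy^\beta$, where $y^\beta$ has degree $k-1$ and lies outside the ideal. So the sum is at most $\sum_\beta\sum_i(\beta_i+1)=(k-1+r)m_{k-1}$.

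Introduce variables $u=(u_1,\dots,u_b)$, and let $n_k=\binom{k+b}{b}$ be the number of monomials $u^\gamma$ with $|\gamma|\leq k$.

\begin{lemma}\label{zero}
Fix $k\geq1$ and $\varepsilon>0$, and let $D$ be sufficiently large. Let $F=\sum_{|\gamma|\leq k}u^\gamma F_\gamma$ be nonzero, with $F_\gamma\in A(D,k)$. Suppose that for every $t\in B$ the series $F(x_t(\xi),y_t(\xi),\ell(t))$ has order at least $\varepsilon D$. Then some nonzero polynomial in $\Q[u]$ of degree at most $k+2b\delta n_km_k/\varepsilon$ vanishes on $\ell(B)$.
\end{lemma}

\begin{proof}
Consider first the points $t$ for which $\sum_\gamma\ell(t)^\gamma F_\gamma=0$ in $A$. Applying a linear form on $A(D,k)$ that does not kill every $F_\gamma$, we get a nonzero polynomial of degree at most $k$ that vanishes at these $\ell(t)$. Let $B'$ be the set of the remaining points.

Put $m=n_km_k$ and regard ${\bf F}=(F_\gamma)$ as a section of $(\M_k^\vee)^{n_k}$. The derivations $\partial/\partial\ell_i$ act on this bundle through $\nabla$. The derivatives $\partial^\alpha{\bf F}$ generate a $\nabla$-stable subbundle ${\mathcal N}$, of some rank $\rho$ with $1\leq\rho\leq m$. Those with $|\alpha|<m$ span ${\mathcal N}$ generically, since the span grows strictly with the order until it stabilizes.

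Fix sections $\sigma_i$ that generate $\M_k$ on the affine variety $V^\circ_\C$. Form the matrix $(\langle\partial^\alpha F_\gamma,\sigma_i\rangle)$, with rows indexed by $|\alpha|<m$ and columns by $(\gamma,i)$, and let $W$ be a nonzero minor of size $\rho$. Each $\partial/\partial\ell_i$ is $J^{-1}$ times a polynomial vector field. After multiplication by a fixed power of $J$, therefore, $W$ is a polynomial of degree at most $mD+O(1)$. The implied constant is independent of $D$ and $F$.

Let $t\in B'$. The horizontal linear form $(G_\gamma)\mapsto\sum_\gamma\ell(t)^\gamma\langle G_\gamma,y_t^{\otimes k}\rangle$ does not kill ${\bf F}$, by Lemma~\ref{irred}. So its restriction to ${\mathcal N}$ belongs to a horizontal basis of ${\mathcal N}^\vee$ near $t$. Its value on $\partial^\alpha{\bf F}$ is the corresponding derivative of the given series, which has order at least $\varepsilon D-m$ when $|\alpha|<m$. Hence the wedge of any $\rho$ of these sections vanishes at $t$ to that order, and so does $W$.

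The norm of $W$ under $\ell$ is a nonzero polynomial on $\C^b$ of degree at most $\delta(mD+O(1))$. Its pullback is divisible by $W$ near $t$, and $\ell$ is \'etale at $t$. So the norm has order at least $\varepsilon D-m$ at every point of $\ell(B')$.

We now use the theorem of Waldschmidt and Skoda \cite{W,Sk}: if a nonzero polynomial of degree $D'$ has order at least $\nu\geq1$ at each point of a finite subset of $\C^b$, then a nonzero polynomial of degree at most $bD'/\nu$ vanishes on that subset. For large $D$ it gives a polynomial of degree at most $2b\delta m/\varepsilon$ that vanishes on $\ell(B')$. Since the points are rational, this polynomial can be taken over $\Q$. Multiply it by the one found at the start.
\end{proof}

\section{Interpolation determinant}

We now compare the size of a determinant of Taylor coefficients with its divisibility.

\begin{proposition}\label{key}
Suppose either that $V$ is not geometrically irreducible, or that for each $t\in B$ the set $\Sigma_t=\{p\mid\tau_p(t)\neq\tau_p(V)\}$ has lower density at least $\theta$. Then some polynomial separates $B$.
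\end{proposition}

\begin{proof}
We may assume \eqref{reduction}. Then $V$ is geometrically irreducible, so the second hypothesis holds. Put
\[ \mu=\bigg\lceil\frac{16\log(2H)}{\theta}\bigg\rceil,\qquad k=\bigg\lceil\frac{8\,b!\,(2\mu)^b(r+b\kappa)}{\theta}\bigg\rceil,\qquad \varepsilon=\frac{\theta\mu}{8(1+2L+2ck)}. \]
The numbers $\mu$, $k$, $n_k$, and $1/\varepsilon$ are moderate, and so is $m_k$ by \eqref{macaulay}. We keep these numbers, $V$, and the finite set $B$ fixed, and let the integer $D$ tend to infinity. Put
\[ P=\mu D,\qquad\nu=\lceil\varepsilon D\rceil,\qquad R=n_k\chi(D,k). \]

Choose monomials $x^\iota y^\beta$, with $|\iota|\leq D$ and $|\beta|=k$, that form a basis of $A(D,k)$. Consider the matrix whose $R$ rows are indexed by the products $x^\iota y^\beta u^\gamma$ with $|\gamma|\leq k$, and whose columns are indexed by the pairs $(t,\alpha)$ with $t\in B$ and $|\alpha|<\nu$. The entry is the coefficient of $\xi^\alpha$ in
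\begin{equation}\label{entry}
x_t(\xi)^\iota\,y_t(\xi)^\beta\,\ell(t)^\gamma.
\end{equation}
If the rows are dependent for arbitrarily large $D$, then Lemma~\ref{zero} gives a polynomial of moderate degree whose composite with $\ell$ separates $B$. Suppose instead that for every large $D$ there are $R$ independent columns. Choose such columns, and let $R_t$ be the number of them that belong to $t$, so that $\sum_tR_t=R$. We shall reach a contradiction.

Multiply the column $(t,\alpha)$ by $q_t^{D+k}M_t^\nu d_\nu^{ck}$. By Lemma~\ref{local}(b) its entries become integers. By Lemma~\ref{local}(a) and Cauchy's inequality, these integers are
\[ O\big((2H)^{2D}e^{(2L+2ck)\nu}\big). \]
Let $\Lambda$ be the determinant of the chosen columns after this multiplication. It is a nonzero integer. Since $\log R=o(D)$, our choice of $\mu$ and $\varepsilon$ gives
\begin{equation}\label{upper}
\log|\Lambda|\leq R\big(2D\log(2H)+(2L+2ck)\nu+o(D)\big)\leq RP\big(\theta/4+o(1)\big).
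\end{equation}

For the lower bound, let $A_\Z(D',k')\subseteq A(D',k')$ be the lattice spanned by the monomials of degree at most $D'$ in $x$ and of degree $k'$ in $y$. The bigraded ring $\tilde A=\bigoplus_{D',k'}A_\Z(D',k')$ is finitely generated over $\Z$, and $\tilde A\otimes\C$ is a domain. Hence $\tilde A/p\tilde A$ is a domain for large $p$ \cite[Th\'eor\`eme~9.7.7]{EGA}. Its component of bidegree $(D',k')$ has dimension $\chi(D',k')$.

Let $p$ be a prime with $\nu<p\leq P$. When $D$ is large, every such $p$ is large and divides none of the numbers $M_0q_tM_t$. The polynomial $z_p$ of Lemma~\ref{zp} defines an element of $\tilde A/p\tilde A$ of bidegree $(\kappa P,1)$. This element is nonzero, since otherwise setting $y=v$ would contradict Lemma~\ref{zp}(a). So the component of $\tilde A/(p,z_p)$ of bidegree $(D+kP,k)$ has dimension
\[ R_0=\chi(D+kP,k)-\chi(D+(k-\kappa)P,k-1). \]
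Suppose that $p\in\Sigma_t$ and $|\alpha|<\nu$. By Lemma~\ref{zp}(b), taking the coefficient of $\xi^\alpha$ in $G(x_t,y_t)$ modulo $p$ is a well-defined linear form on this component. Moreover, because $t$ is rational,
\[ \ell_i(x_t(\xi))^p=(\ell_i(t)+\xi_i)^p\equiv\ell_i(t)\pmod{(p,\xi_i^p)}. \]
Therefore the coefficient of $\xi^\alpha$ in \eqref{entry} is congruent to the value of this linear form on the polynomial
\[ G=x^\iota y^\beta\ell(x)^{p\gamma}. \]
This $G$ has degree at most $D+kP$ in $x$, and it does not depend on $t$. It follows that all the columns $(t,\alpha)$ with $p\in\Sigma_t$ together span a space of dimension at most $R_0$ modulo $p$. Thus
\begin{equation}\label{ord}
{\rm ord}_p\,\Lambda\geq\bigg(\sum_{t:\,p\in\Sigma_t}R_t\bigg)-R_0.
\end{equation}

By \eqref{hilbert}, \eqref{macaulay}, and the inequality $n_k\geq k^b/b!$, we have
\begin{align*}
\lim_{D\to\infty}\frac{R_0}{R}&=\frac{m_k(1+k\mu)^b-m_{k-1}(1+(k-\kappa)\mu)^b}{n_km_k}\\
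&\leq\frac{(1+k\mu)^b}{n_k}\bigg(1-\Big(1-\frac rk\Big)\Big(1-\frac\kappa k\Big)^b\bigg)
\leq b!\,(2\mu)^b\,\frac{r+b\kappa}{k}\leq\frac\theta8.
\end{align*}
Also $\nu\leq\theta P/8+1$. The hypothesis and the prime number theorem therefore give, for each $t\in B$,
\[ \sum_{p\in\Sigma_t,\ \nu<p\leq P}\log p\geq\big(7\theta/8-o(1)\big)P. \]
Multiply \eqref{ord} by $\log p$ and sum over $\nu<p\leq P$. The result is
\[ \log|\Lambda|\geq RP\big(3\theta/4-o(1)\big), \]
which contradicts \eqref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{main}$]
Say that $V$ {\it serves}\/ a point $t\in V(\Q)$ if $V$ is geometrically irreducible and $\{p\mid\tau_p(t)\neq\tau_p(V)\}$ has lower density less than $\theta$. This is the condition required in the theorem. We construct ${\mathcal V}$ by descending through the dimensions, starting from $V=S_\Q$.

Let $V$ be irreducible, of dimension $b\geq1$ and degree $\delta$. Put $V$ into ${\mathcal V}$ if it is geometrically irreducible. Let $B$ be the set of points of $V(\Q)$ of height at most $H$ that $V$ does not serve. By Proposition~\ref{key} and B\'ezout's theorem, $B$ is covered by irreducible subvarieties of dimension $b-1$ and of total degree at most $\delta(\delta\theta^{-1}\log H)^C$. Repeat the construction with each of them. When we reach dimension zero, we put the rational points into ${\mathcal V}$; each serves itself.

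If the total degree at one stage is $T$, then at the next it is at most $T^{C+1}(\theta^{-1}\log H)^C$. There are $\dim S_\Q$ steps, so the sum of all the degrees is bounded by a fixed power of $\theta^{-1}\log H$.
\end{proof}

\section{Ordinary fibers}

To deduce the corollaries we need to know that certain subvarieties are generically ordinary. Let ${\mathcal P}$ be either $\HH^1$ for a family of curves or of abelian varieties, or the primitive part of $\HH^w$ for a family of hypersurfaces as in Corollary~\ref{hyp}. Let $G$ be the symplectic or special orthogonal group of the polarization on a fiber of ${\mathcal P}$.

\begin{lemma}\label{big}
Let $V\subseteq S$ be geometrically irreducible. Suppose that the Zariski closure of the monodromy of ${\mathcal P}$ on the smooth locus of $V$ contains $G$. Then for large $p$ the generic fiber over $V_p$ is ordinary.
\end{lemma}

\begin{proof}
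We first record a fact of linear algebra over an algebraically closed field of odd characteristic. Consider a symplectic space of dimension at least $2g$, or a nondegenerate quadratic space of dimension greater than $2g$. Then every subspace $K$ of codimension $g$ has an isotropic complement. Indeed, for $g\geq1$ the isotropic vectors form an irreducible variety that spans the space. So there is an isotropic $u\notin K\cup K^\perp$. The image of $K\cap u^\perp$ in $u^\perp/u$ has codimension $g-1$, and we conclude by induction. Recall also that $G$ acts transitively on the isotropic subspaces of dimension $g$.

For hypersurfaces and $p\nmid d$, the projection of $\HH^w$ onto ${\mathcal P}$ respects $\nabla$ and both filtrations, and the rest of the cohomology is spanned by powers of the hyperplane class. In all cases, then, it suffices to show that $F^i\cap C_{i-1}=0$ in ${\mathcal P}$ at the generic point of $V_p$, for each $i$.

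Shrink $V$ so that it is smooth and affine and $\det F^i$ has a generator $v_i$. Let $\M$ be the subbundle of the exterior power of ${\mathcal P}$ spanned by the derivatives of $v_i$ of all orders; finitely many suffice. Fix $t\in V(\overline\Q)$. The fiber $\M_t$ is stable under monodromy, so it contains $Gv_i(t)$. Both statements persist modulo every prime of large residue characteristic $p$.

Suppose that $F^i\cap C_{i-1}\neq0$ generically on $V_p$, that is, $\det C_{i-1}\wedge v_i=0$. Since $C_{i-1}$ is $\nabla$-stable, differentiation gives $\det C_{i-1}\wedge\M=0$. So at the reduction of $t$, no translate of $F^i$ by $G(\overline\F_p)$ is a complement of $C_{i-1}$.

If $i>w/2$, then $F^i$ is isotropic, and this contradicts the first paragraph with $K=C_{i-1}$. If $i\leq w/2$, then $F^i=(F^{w+1-i})^\perp$, and we take $K=C_{i-1}^\perp$. The condition on the dimension holds for even $w$ because the middle primitive Hodge number is nonzero.
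\end{proof}

\begin{proof}[Proof of Corollary $\ref{curve}$]
A member $V$ of ${\mathcal V}$ is either a point or a dense open subset of $S$. In the second case $\tau_p(V)=\tau_p(S)$ for large $p$. This proves the first assertion, and Lemma~\ref{big} gives the second.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{hyp}$]
Let $S$ be the space of smooth hypersurfaces. The algebraic monodromy group of ${\mathcal P}$ on $S$ has identity component $G$ \cite{Be}, so $G$ is also the derived group of the generic Mumford--Tate group. Let $Z$ be the union of the irreducible subvarieties of $S_\C$ that are not Hodge generic and on which the period map is not constant. Baldi, Klingler, and Ullmo \cite[Corollary~1.6]{BKU} proved that, for our values of $(w,d)$, the set $Z$ is a proper Zariski closed subset.

Let $t\notin Z$ be one of the points to be counted, and let $V\in{\mathcal V}$ serve $t$. Suppose that the period map is not constant on $V$. Then $V$ is Hodge generic. Its connected algebraic monodromy group is nontrivial by the theorem of the fixed part, and it is normal in $G$ by \cite[Theorem~1]{A}. As $G$ is almost simple, this group is $G$. By Lemma~\ref{big}, the ordinary primes of $\X_t$ then have upper density greater than $1-\theta$, contrary to the choice of $t$.

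So the period map is constant on $V$. By the infinitesimal Torelli theorem \cite{G}, the variety $V$ maps to a single point of the moduli space of smooth hypersurfaces. The number of isomorphism classes is therefore at most the cardinality of ${\mathcal V}$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{toric}$]
Let $S\subseteq\PP^N$ be the dense open set where $\lambda_0\neq0$ and $f_\lambda$ is nondegenerate with respect to $\Delta$. Choose a smooth projective toric variety $T$ whose fan refines the normal fan of $\Delta$, and let ${\mathcal L}$ be the line bundle defined by $\Delta$. The closures $X_\lambda\subseteq T$ of the hypersurfaces $f_\lambda=0$ form a smooth projective family over $S$.

The space $H^{n-1}(X_\lambda,{\mathcal O})\cong H^n(T,{\mathcal L}^{-1})$ has a basis indexed by the interior lattice points of $\Delta$, so it is a line. Modulo $p$, Frobenius acts on it by $\eta\mapsto f_\lambda^{p-1}\eta^p$. Its matrix is thus the coefficient of $x^{(p-1){\bf a}_0}$ in $f_\lambda^{p-1}$ (compare \cite{K2,HLYY}), which is
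\[ \sum_{k=0}^{p-1}\binom{p-1}{k}\lambda_0^{p-1-k}c_k(\lambda)\equiv\lambda_0^{p-1}\Phi_1(\lambda)\pmod p. \]
Hence, for $\lambda\in S(\Q)$ and large $p$, we have $\lambda\in{\mathcal D}_+(p)$ if and only if $F^1\cap C_0=0$ in degree $n-1$.

As a polynomial in $1/\lambda_0$, the truncation $\Phi_1$ has constant term $1$. So this condition holds at the generic point of $S_p$, and also at the generic point of the reduction of the pencil. The second assertion now follows from Corollary~\ref{curve}.

For the first, an exceptional point of height at most $H$ lies either on the fixed set $\PP^N\setminus S$ or on some $V\in{\mathcal V}$ of dimension less than $N$. Each such $V$ is contained in a hypersurface of degree at most $\deg V$, and we take the union of these hypersurfaces with a fixed one containing $\PP^N\setminus S$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Adolphson and S. Sperber, $A$-hypergeometric series associated to a lattice polytope with a unique interior lattice point, arXiv preprint (2013).

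\bibitem{A} Y. Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, Compositio Math. {\bf 82} (1992).

\bibitem{BKU} G. Baldi, B. Klingler, and E. Ullmo, On the distribution of the Hodge locus, Invent. Math. {\bf 235} (2024); arXiv:2107.08838.

\bibitem{Be} A. Beauville, Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes, in Lecture Notes in Math. {\bf 1194}, Springer, 1986.

\bibitem{BO} P. Berthelot and A. Ogus, {\it Notes on crystalline cohomology}, Princeton Univ. Press, 1978.

\bibitem{BB} D. Bertrand and F. Beukers, \'Equations diff\'erentielles lin\'eaires et majorations de multiplicit\'es, Ann. Sci. \'Ecole Norm. Sup. {\bf 18} (1985).

\bibitem{BNZ} G. Binyamini, D. Novikov, and B. Zak, Wilkie's conjecture for Pfaffian structures, Ann. of Math. {\bf 199} (2024).

\bibitem{BZ} F. Bogomolov and Yu. Zarhin, Ordinary reduction of K3 surfaces, Cent. Eur. J. Math. {\bf 7} (2009).

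\bibitem{BP} E. Bombieri and J. Pila, The number of integral points on arcs and ovals, Duke Math. J. {\bf 59} (1989).

\bibitem{Bo} J.-B. Bost, Algebraic leaves of algebraic foliations over number fields, Publ. Math. IH\'ES {\bf 93} (2001).

\bibitem{CL} T. Can and Y. Lin, Density of $\mu$-ordinary primes for K3 surfaces, arXiv:2609.34093.

\bibitem{CLMPT} V. Cantoral-Farf\'an, W. Li, E. Mantovan, R. Pries, and Y. Tang, Positive density of primes of ordinary reduction for abelian varieties of simple signature, arXiv:2508.11174.

\bibitem{D} P. Deligne, Un th\'eor\`eme de finitude pour la monodromie, in Progr. Math. {\bf 67}, Birkh\"auser, 1987.

\bibitem{ELV} J. Ellenberg, B. Lawrence, and A. Venkatesh, Sparsity of integral points on moduli spaces of varieties, Int. Math. Res. Not. (2023).

\bibitem{F} F. Fit\'e, Ordinary primes for some varieties with extra endomorphisms, arXiv:2005.10185.

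\bibitem{G} P. Griffiths, On the periods of certain rational integrals, I, II, Ann. of Math. {\bf 90} (1969).

\bibitem{EGA} A. Grothendieck, \'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie, Publ. Math. IH\'ES {\bf 28} (1966).

\bibitem{HB} D. R. Heath-Brown, An estimate for Heilbronn's exponential sum, in Progr. Math. {\bf 139}, Birkh\"auser, 1996.

\bibitem{HLYY} A. Huang, B. Lian, S.-T. Yau, and C. Yu, Hasse--Witt matrices, unit roots and period integrals, arXiv:1801.01189.

\bibitem{I} L. Illusie, Ordinarit\'e des intersections compl\`etes g\'en\'erales, in {\it The Grothendieck Festschrift}, Vol.~II, Birkh\"auser, 1990.

\bibitem{IKN} L. Illusie, K. Kato, and C. Nakayama, Quasi-unipotent logarithmic Riemann--Hilbert correspondences, J. Math. Sci. Univ. Tokyo {\bf 12} (2005).

\bibitem{JR} K. Joshi and C. S. Rajan, Frobenius splitting and ordinarity, arXiv:math/0110070.

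\bibitem{Ka} K. Kato, Logarithmic structures of Fontaine--Illusie, in {\it Algebraic analysis, geometry, and number theory}, Johns Hopkins Univ. Press, 1989.

\bibitem{K1} N. Katz, Nilpotent connections and the monodromy theorem: applications of a result of Turrittin, Publ. Math. IH\'ES {\bf 39} (1970).

\bibitem{K2} N. Katz, Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration), Invent. Math. {\bf 18} (1972).

\bibitem{KKMS} G. Kempf, F. Knudsen, D. Mumford, and B. Saint-Donat, {\it Toroidal embeddings I}, Lecture Notes in Math. {\bf 339}, Springer, 1973.

\bibitem{MS} M. Musta\c{t}\u{a} and V. Srinivas, Ordinary varieties and the comparison between multiplier ideals and test ideals, Nagoya Math. J. {\bf 204} (2011).

\bibitem{O} A. Ogus, Hodge cycles and crystalline cohomology, in Lecture Notes in Math. {\bf 900}, Springer, 1982.

\bibitem{PW} J. Pila and A. Wilkie, The rational points of a definable set, Duke Math. J. {\bf 133} (2006).

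\bibitem{P} R. Pink, $\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture, J. Reine Angew. Math. {\bf 495} (1998).

\bibitem{Sal} P. Salberger, Counting rational points on projective varieties, Proc. London Math. Soc. {\bf 126} (2023).

\bibitem{Saw} W. Sawin, Ordinary primes for abelian surfaces, C. R. Math. Acad. Sci. Paris {\bf 354} (2016).

\bibitem{Sk} H. Skoda, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ et applications arithm\'etiques, in Lecture Notes in Math. {\bf 578}, Springer, 1977.

\bibitem{St} J. Steenbrink, Limits of Hodge structures, Invent. Math. {\bf 31} (1976).

\bibitem{Ste} S. A. Stepanov, The number of points of a hyperelliptic curve over a finite prime field, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 33} (1969).

\bibitem{W} M. Waldschmidt, Propri\'et\'es arithm\'etiques de fonctions de plusieurs variables (II), in Lecture Notes in Math. {\bf 578}, Springer, 1977.

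\bibitem{Z} H. J. Zhu, Generically ordinary one-parameter hyperelliptic families are dense, arXiv:2608.22779.

\end{thebibliography}

\end{document}
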